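\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=20mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Conjugate radius, area of essential two-spheres,\\ and spectral scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a homotopically nontrivial two-sphere in a complete Riemannian manifold of conjugate radius at least $\ell$ has area at least $4\ell^2/\pi$. The constant is sharp, and no condition on the dimension or the curvature is needed. We deduce the sharp bound for the conjugate radius of an open three-manifold in terms of the bottom of the spectrum at infinity of $-a\Delta+\Scal$, for all $0<a<6$. This answers a question of D.~Liu.
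\end{abstract}

\section{Introduction}

This paper studies how small a homotopically nontrivial two-sphere can be in a manifold whose short geodesics have no conjugate points. Our main result (Theorem \ref{thm:area}) implies that
\begin{equation}\label{eq:intro}
\area(f)\ge \frac{4}{\pi}\conj(M)^2
\end{equation}
for every smooth map $f:S^2\to M$ which is not null-homotopic. Here $M$ is a complete Riemannian manifold of any dimension and $\conj(M)$ is its conjugate radius. From a local form of \eqref{eq:intro} we obtain a sharp inequality between the conjugate radius and the spectrum at infinity of an open three-manifold (Theorem \ref{thm:open}). This settles the question posed by Liu in \cite[Section 1.6]{L26}.

Two special cases of \eqref{eq:intro} are classical. By averaging the index form, Green \cite{G63} showed that a closed $n$-manifold with mean scalar curvature at least $n(n-1)$ has conjugate radius at most $\pi$. With the Gauss--Bonnet theorem, this gives \eqref{eq:intro} when $M$ is itself a two-sphere. Secondly, if the sectional curvature is at most $1$, then every minimal two-sphere has area at least $4\pi$ by the Gauss equation. Neither argument applies in general: the geodesics of $M$ leave the sphere, and a bound on the conjugate radius gives no upper bound on the curvature.

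For open manifolds, that is, complete connected noncompact manifolds without boundary, Gromov conjectured that the round cylinder takes the place of the round sphere in Green's theorem (see \cite[Section 1]{L26} for the statement and its history). Ge--Zhang \cite{GZ26} extended Green's bound to open manifolds whose Laplacian has no spectral gap. Ge--Li \cite{GL26} proved that $\conj(M)\le 2\pi/3$ for open three-manifolds with $\Scal\ge6$. Liu \cite{L26} then obtained the cylindrical constant in dimension three, under a weaker hypothesis: if the bottom of the spectrum at infinity of $-a\Delta+\Scal$ is at least $\sigma>0$ and $0<a\le16/3$, then the conjugate radius at infinity is at most $\pi\sqrt{2/\sigma}$. He also showed that no universal bound exists for $a\ge6$. For $16/3<a<6$ he proved the bound $\pi\sqrt{2C_a/\sigma}$ with
\begin{equation}\label{eq:Ca}
C_a=\min\left\{\frac32,\ \frac{8-a}{4(6-a)}\right\}>1,
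\end{equation}
and asked whether $C_a$ can be replaced by $1$.

The sharp estimate in \cite{L26} comes from cutting a sphere along one short curve into two disks of small area. The restriction $a\le16/3$ enters in the length estimate for this curve, and the alternative argument given there, by partitioning the area, loses the factor $3/2$. We show that the area alone suffices, with no loss.

Our proof has two steps. We first record on the sphere itself what the exponential map of $M$ says about short loops. The result is a locally constant function on short loops which is additive on theta graphs (Definition \ref{def:filling}). Its construction follows the exponential cones of Liu \cite[Section 3]{L26}, which refine a lifting argument of Ge--Li \cite{GL26}. We then discard $M$ and evolve the sphere by the Ricci flow. We prove that the function survives at a scale $r(t)$ whose square decreases at any rate greater than $2\pi^2$, the rate for the diameter of a round sphere. This bounds the extinction time, and hence the area, from below. Both steps are carried out in Section \ref{sect:area}.

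Following a variational quantity along the Ricci flow up to extinction is an idea of Perelman \cite{P03} and Colding--Minicozzi \cite{CM05}. It was used to prove sharp inequalities in \cite{BBEN10, MN12}. The critical configurations which we meet are closed geodesics and weighted geodesic theta graphs. They also occur in the min-max theory of the distance function due to Montezuma--Ribeiro \cite{MR25}.

In Section \ref{sect:open}, we combine Theorem \ref{thm:area} with weighted $\mu$-bubbles to answer Liu's question. We also remove the factor $C_a$ from his local estimate on balls.

In Section \ref{sect:closed}, we give sharp bounds for the conjugate radius of some closed manifolds, in dimension three and higher.

\section{Preliminaries}

This section fixes the notation, states our hypothesis on the sphere, and defines filling functions. All manifolds and metrics are smooth.

Let $M$ be a complete Riemannian manifold. For an open set $U\subset M$, let $\conj(U)$ be the infimum of the lengths of the geodesic segments in $U$ with conjugate endpoints, where $\inf\emptyset=\infty$. Let $S$ be the oriented two-sphere. We work under the following assumption, whose first part is condition (1.2) of \cite{L26}.

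\begin{assum}\label{assum:f}
The set $U\subset M$ is open, $f:S\to U$ is smooth, $0<\ell<\infty$, and:
\begin{enumerate}
\item[(i)] every geodesic segment of $M$ of length less than $\ell$ with both endpoints in $f(S)$ lies in $U$ and has nonconjugate endpoints;
\item[(ii)] $f$ is not null-homotopic in $U$.
\end{enumerate}
\end{assum}

For $U=M$, condition (i) holds whenever $\ell\le\conj(M)$.

A \emph{path} is a continuous map $[0,1]\to S$ of finite length, and a \emph{loop} is a continuous map $\R/\Z\to S$ of finite length. We measure the distance between paths, or between loops, uniformly in a fixed background metric. The length in a metric $g$ is denoted by $L_g$; it is lower semicontinuous. A \emph{reparametrization} is a composition with a continuous nondecreasing surjection of $[0,1]$, or with a continuous monotone circle map of degree one. Every path or loop is a reparametrization of one with constant speed. If paths $\alpha,\beta$ have the same initial point and the same terminal point, we say that they have \emph{common endpoints}. We then write $\alpha\bar\beta$ for the loop which follows $\alpha$ and returns along $\beta$.

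Fix a two-form on $S$ with integral $1$, and let $\eta_p$ be a primitive of it on $S\setminus\{p\}$. A loop $\omega$ misses some point $p$, and its signed area
\[
{\cal A}(\omega)=\int_\omega\eta_p \pmod 1
\]
does not depend on $p$. It is invariant under reparametrization. It is continuous on each set of loops of bounded length, because line integrals converge under uniform convergence with bounded variation. For paths with common endpoints,
\[
{\cal A}(\gamma_1\bar\gamma_2)+{\cal A}(\gamma_2\bar\gamma_3)+{\cal A}(\gamma_3\bar\gamma_1)=0.
\]

A \emph{cap} of $\omega$ is a real number $m\equiv{\cal A}(\omega)\pmod1$. Since $\pi_2(S)=\Z$, the signed area identifies the homotopy classes of disks spanning $\omega$ with the caps of $\omega$. Along a homotopy of loops of bounded length, a cap has a unique continuous extension. If such homotopies converge uniformly with a common length bound, and their initial caps converge, then so do their final caps.

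For a metric $g$ on $S$ and $r>0$, put
\[
{\cal L}(g,r)=\{(\omega,m)\mid L_g(\omega)\le 2r,\ m\text{ is a cap of }\omega\}.
\]
The distance on this set is the uniform distance of the loops plus the distance of the caps. A \emph{theta graph} for $(g,r)$ consists of three paths $\gamma_1,\gamma_2,\gamma_3$ with common endpoints and $L_g(\gamma_i)\le r$, together with caps $m_i$ of $\gamma_i\bar\gamma_{i+1}$ such that $m_1+m_2+m_3=0$. Indices are taken modulo $3$, and the paths may intersect or coincide. Its \emph{faces} are the three elements $(\gamma_i\bar\gamma_{i+1},m_i)$ of ${\cal L}(g,r)$.

\begin{defn}\label{def:filling}
Let $G$ be an abelian group and let $e\in G$ be nonzero. A \emph{filling function} for $(g,r)$ is a map $\Phi:{\cal L}(g,r)\to G\cup\{\infty\}$ with the following properties.
\begin{enumerate}
\item[(F1)] $\Phi$ is locally constant.
\item[(F2)] $\Phi(\omega,m+1)=\Phi(\omega,m)+e$, and $\Phi(\omega,0)=0$ if $\omega$ is constant.
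\item[(F3)] If $\Phi$ is finite on two faces of a theta graph, then it is finite on the third face, and the three values have sum zero.
\end{enumerate}
Here $\infty+e=-\infty=\infty$.
\end{defn}

By (F1), $\Phi$ is constant along homotopies in ${\cal L}(g,r)$. In particular, it is invariant under reparametrization.

Let $K$ denote the Gaussian curvature. For a geodesic $\gamma:[0,r]\to(S,g)$ parametrized by arc length, and a smooth function $\phi$ on $[0,r]$, set
\[
I_\gamma(\phi)=\int_0^r\left(\phi'(s)^2-K(\gamma(s))\phi(s)^2\right){\rm d}s.
\]
We call $\gamma$ \emph{stable} if $I_\gamma(\phi)\ge0$ whenever $\phi(0)=\phi(r)=0$. We abbreviate ${\sf s}(s)=\sin(\pi s/r)$ and ${\sf c}(s)=\cos(\pi s/r)$, so that
\begin{equation}\label{eq:sincos}
I_\gamma({\sf s})+I_\gamma({\sf c})=\frac{\pi^2}{r}-\int_\gamma K.
\end{equation}
For a stable geodesic we define
\[
\delta(\gamma)=\min\left\{I_\gamma({\sf s}),\ \pi^2/r\right\}\ge0.
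\]

We finally recall the theorem of Hamilton and Chow.

\begin{thm}[\cite{H88, C91}]\label{thm:flow}
Let $g$ be a metric on $S$ of area $A$. The Ricci flow $\partial_tg_t=-2K_{g_t}g_t$ with $g_0=g$ exists for $0\le t<A/(8\pi)$. As $t\to A/(8\pi)$, the metrics $(1-8\pi t/A)^{-1}g_t$ converge smoothly to a metric of constant curvature.
\end{thm}

\section{Lower bound of the area}\label{sect:area}

\begin{thm}\label{thm:area}
Suppose that Assumption {\rm\ref{assum:f}} holds.
\begin{enumerate}
\item[{\rm(i)}] If $g$ is a metric on $S$ for which $f$ does not increase lengths, then
\[
\area(S,g)\ge\frac{4\ell^2}{\pi}.
\]
The same bound holds for the area of the map $f$, counted with multiplicity.
\item[{\rm(ii)}] If such a metric $g$ has area $4\ell^2/\pi$, then it has constant curvature $\pi^2/\ell^2$, and $f$ is a totally geodesic isometric immersion of $(S,g)$.
\end{enumerate}
\end{thm}

A round slice of $S^2\times\R^{n-2}$ gives equality in every dimension $n\ge2$. Liu \cite[Theorem 1.2]{L26} proved the inequality $\ell^2\lambda_1(-b\Delta_g+K)\le\pi^2$ for $0<b\le3$ and for spheres which are nontrivial in $H_2(U;\R)$. Since the constant test function gives $\lambda_1(-b\Delta_g+K)\le4\pi/\area(S,g)$, Theorem \ref{thm:area} implies that inequality for every $b>0$.

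\subsection{Construction of a filling function}

The next lemma adapts the difference classes of \cite[Section 3]{L26} from embedded disks to arbitrary capped loops.

\begin{lem}\label{lem:construct}
Under Assumption {\rm\ref{assum:f}}, let $g$ be as in Theorem {\rm\ref{thm:area} (i)}. Then $(g,r)$ has a filling function for every $r\in(0,\ell)$.
\end{lem}

\begin{proof}
We may assume that $U$ is connected. Lift $f$ to a map $\tilde f$ into the universal cover $\tilde U$. Put $G=H_2(\tilde U;\Z)$ and $e=\tilde f_*[S]$. By Assumption \ref{assum:f} (ii) and the Hurewicz theorem, $e\ne0$.

Consider
\[
Z=\{(p,q,v)\mid p,q\in S,\ v\in T_{f(p)}M,\ |v|<\ell,\ \exp_{f(p)}v=f(q)\}.
\]
By Assumption \ref{assum:f} (i) and the implicit function theorem, the projection $Z\to S\times S$ is a local diffeomorphism. The set $Z_r=Z\cap\{|v|\le r\}$ is compact. A \emph{lift} of a path $\gamma$ starting at $p$ is a continuous curve $v(s)$ with $v(0)=0$ and $(p,\gamma(s),v(s))\in Z$. Lifts are unique, and the Gauss lemma gives
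\begin{equation}\label{eq:gauss}
\bigl||v(s')|-|v(s)|\bigr|\le L_g(\gamma|_{[s,s']}).
\end{equation}
By the compactness of $Z_r$, every path of length at most $r$ therefore has a lift.

Let $(\omega,m)\in{\cal L}(g,r)$, and regard $\omega$ as a path starting at $p=\omega(0)$. If $\omega$ has no lift with $v(1)=0$, put $\Phi(\omega,m)=\infty$. If it has such a \emph{closed lift}, then the cone
\[
(\xi,s)\mapsto\exp_{f(p)}(\xi v(s)),\qquad 0\le\xi\le1,
\]
is a disk in $U$ spanning $f\circ\omega$. Glue it, with reversed orientation, to the image under $f$ of a disk representing the cap $m$. Lift the resulting sphere to $\tilde U$ so that its equator is $\tilde f\circ\omega$, and let $\Phi(\omega,m)\in G$ be its homology class. Then (F2) holds.

We next check (F1). By \eqref{eq:gauss}, a closed lift of a loop of length at most $2r$ lies in $Z_r$. At the points of $Z_r$, the projection has local inverses on balls of a uniform radius. Hence the closed lifts of a convergent sequence of such loops are equicontinuous, and the limit loop also has a closed lift. Thus $\{\Phi=\infty\}$ is open.

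Suppose that $\omega$ has a closed lift. Using the local inverses along it, we see that every continuous closed curve near $\omega$ has a closed lift, which depends continuously on the curve. If $(\omega',m')\in{\cal L}(g,r)$ is near $(\omega,m)$, join $\omega$ to $\omega'$ pointwise by short geodesics. The resulting cylinder misses a fixed point $q$, so its signed area is $\int_{\omega'}\eta_q-\int_\omega\eta_q$, which is small. Adding the cylinder to the cap $m$ therefore gives the cap $m'$. The spheres defining $\Phi(\omega,m)$ and $\Phi(\omega',m')$ are then homotopic. This proves (F1).

Finally, the three paths of a theta graph lift to the same tangent space. A face has a closed lift exactly when its two paths have lifts with the same terminal vector. If this holds for two faces, it holds for the third. In that case the three cones form a cone over the whole graph, and each edge occurs in them twice, with opposite signs. The three spanning disks form a cycle in $S$ of signed area $m_1+m_2+m_3=0$, which is null-homologous. This proves (F3).
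\end{proof}

\subsection{Deformation of the metric}

In this subsection, $(g_t)_{0\le t\le T}$ is a smooth family of metrics on $S$ with
\[
\partial_tg_t=-2h_tg_t,
\]
and $r(t)$ is a smooth positive function. We write $L_t=L_{g_t}$. A fixed curve $\gamma$ satisfies $\frac{\rm d}{{\rm d}t}L_t(\gamma)=-\int_\gamma h_t$, where the integral is taken with respect to $g_t$-arc length.

\begin{prop}\label{prop:transport}
Suppose that for each $t\in[0,T]$, every stable $g_t$-geodesic $\gamma$ of length $r(t)$ satisfies
\begin{equation}\label{eq:speed}
\int_\gamma(h_t-K_{g_t})+\frac{\pi^2}{r(t)}-\delta(\gamma)<-r'(t).
\end{equation}
If $(g_0,r(0))$ has a filling function, then so does $(g_t,r(t))$ for every $t\in[0,T]$.
\end{prop}

We assume \eqref{eq:speed} for the rest of the subsection, and keep $G$ and $e$ fixed. For an interval $J\subset[0,T]$, let
\[
{\cal L}_J=\{(t,\omega,m)\mid t\in J,\ (\omega,m)\in{\cal L}(g_t,r(t))\}.
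\]
A \emph{filling function over $J$} is a locally constant map on ${\cal L}_J$ which is a filling function at each time in $J$.

We first show that every configuration of at most three short paths can be approached from earlier times. This is where the sharp constant appears.

\begin{lem}\label{lem:approx}
Let $\tau\in(0,T]$ and $k\le3$. Let $\gamma_1,\dots,\gamma_k$ be paths with common endpoints and $L_\tau(\gamma_i)\le r(\tau)$. Then there are times $t_j<\tau$ with $t_j\to\tau$, and paths $\gamma_{1,j},\dots,\gamma_{k,j}$ with common endpoints, such that $\gamma_{i,j}\to\gamma_i$ and $L_{t_j}(\gamma_{i,j})\le r(t_j)$.
\end{lem}

\begin{proof}
Write $r=r(\tau)$ and $h=h_\tau$. All geometric quantities refer to $g_\tau$.

\emph{Step 1: reductions.} Since we can reparametrize the approximating paths, we may assume that each $\gamma_i$ has constant speed. We may then discard repetitions. Suppose that some $\gamma_i$ is not a geodesic of length $r$. Either it is shorter than $r$, or it has arbitrarily short subarcs which are not minimizing. In both cases it is a limit of paths of length less than $r$ with the same endpoints. Such a path stays shorter than $r(t)$ after a small change of its endpoints and of the time $t$. By a diagonal argument, we may discard $\gamma_i$ too. If no path remains, we are done.

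We may thus assume that $\gamma_1,\dots,\gamma_k$ are distinct geodesics of length $r$ from $x$ to $y$. We parametrize them by arc length and put $v_i=\dot\gamma_i(0)$ and $w_i=\dot\gamma_i(r)$. Suppose that the assertion fails for them.

\emph{Step 2: variation formulas.} Call $V=(V_i)$ \emph{admissible} if $V_i$ is a smooth vector field along $\gamma_i$, and $V(0)=V_i(0)$ and $V(r)=V_i(r)$ do not depend on $i$. The first variation of the length of $\gamma_i$ is
\[
D_i(V)=\langle V(r),w_i\rangle-\langle V(0),v_i\rangle.
\]
A \emph{multiplier} is a probability vector $(\mu_i)$ with $\sum_i\mu_iD_i=0$, that is,
\[
\sum_i\mu_iv_i=0,\qquad\sum_i\mu_iw_i=0.
\]
Three or fewer distinct unit vectors are affinely independent, so there is at most one multiplier. By separating an affine subspace of $\R^k$ from the open negative orthant, we obtain the following alternative for each $(c_i)\in\R^k$:
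\begin{quote}
either some admissible $W$ satisfies $D_i(W)+c_i<0$ for all $i$, or the multiplier exists and $\sum_i\mu_ic_i\ge0$.
\end{quote}

For admissible $W$, we have
\[
L_{\tau-\varepsilon}(\exp(\varepsilon W_i))-r(\tau-\varepsilon)
=\varepsilon\left(D_i(W)+\int_{\gamma_i}h+r'(\tau)\right)+o(\varepsilon).
\]
As the assertion fails, the coefficients of $\varepsilon$ cannot all be negative. Hence the multiplier exists, and
\begin{equation}\label{eq:first}
\sum_i\mu_i\int_{\gamma_i}h\ge-r'(\tau).
\end{equation}

Let $V$ and $W$ be admissible, and let $\phi_i$ be the normal component of $V_i$. The second variation formula reads
\[
L_\tau\left(\exp\left(\varepsilon V_i+\tfrac12\varepsilon^2W_i\right)\right)
=r+\varepsilon D_i(V)+\frac{\varepsilon^2}{2}\bigl(D_i(W)+I_{\gamma_i}(\phi_i)\bigr)+o(\varepsilon^2).
\]
These lengths cannot all be less than $r$ for arbitrarily small $\varepsilon>0$, since strict inequalities persist at slightly earlier times. The alternative and the uniqueness of the multiplier now give
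\begin{equation}\label{eq:second}
D_i(V)\le0\ \text{ for all } i\quad\Longrightarrow\quad\sum_i\mu_iI_{\gamma_i}(\phi_i)\ge0.
\end{equation}
In particular, $\gamma_i$ is stable whenever $\mu_i>0$.

\emph{Step 3: the curvature integral.} We claim that
\begin{equation}\label{eq:curv}
\sum_{\mu_i>0}\mu_i\int_{\gamma_i}K\le\sum_{\mu_i>0}\mu_i\left(\frac{\pi^2}{r}-\delta(\gamma_i)\right).
\end{equation}
The right-hand side is nonnegative by the definition of $\delta$. At least two of the $\mu_i$ are positive, so there are two cases.

\begin{enumerate}
\item[(a)] Exactly two weights are positive, say $\mu_1$ and $\mu_2$. Then $v_2=-v_1$ and $w_2=-w_1$, so $\gamma_1\bar\gamma_2$ is a closed geodesic. Let $V$ be a unit normal field along it. Then $D_1(V)=D_2(V)=0$. If $k=3$, extend $V$ admissibly along $\gamma_3$, and change the sign of $V$ if necessary so that $D_3(V)\le0$. By \eqref{eq:second}, $\sum_i\mu_i\int_{\gamma_i}K\le0$, and \eqref{eq:curv} follows.

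\item[(b)] Three weights are positive. The relation $\sum_i\mu_iv_i=0$ gives
\[
\mu_3^2=\mu_1^2+\mu_2^2+2\mu_1\mu_2\langle v_1,v_2\rangle,
\]
and it determines the other inner products in the same way. The same formulas hold for the $w_i$. Hence there is a linear isometry $R:T_xS\to T_yS$ with $Rv_i=w_i$ for all $i$. Put $\psi=1$ if $R$ preserves the orientation, and $\psi={\sf c}$ otherwise.

Let $n_i$ be the positively oriented unit normal along $\gamma_i$. Then $Rn_i(0)=\psi(r)n_i(r)$. For each $z\in T_xS$, we can therefore choose an admissible $V$ with
\[
V(0)=z,\qquad V(r)=Rz,\qquad\phi_i=\langle z,n_i(0)\rangle\,\psi.
\]
It satisfies $D_i(V)=0$ for all $i$. We sum \eqref{eq:second} over $z$ in an orthonormal basis and obtain
\[
\sum_i\mu_iI_{\gamma_i}(\psi)\ge0.
\]
If $\psi=1$, the left-hand side of \eqref{eq:curv} is at most $0$. If $\psi={\sf c}$, it is at most $\sum_i\mu_i(\pi^2/r-I_{\gamma_i}({\sf s}))$ by \eqref{eq:sincos}. So \eqref{eq:curv} holds in both cases.
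\end{enumerate}

By \eqref{eq:speed} and \eqref{eq:curv}, $\sum_i\mu_i\int_{\gamma_i}h<-r'(\tau)$. This contradicts \eqref{eq:first}.
\end{proof}

We next show that the values of a filling function have limits as the time increases.

\begin{lem}\label{lem:limit}
Let $\tau\in(0,T]$, and let $\Phi$ be a filling function over $[0,\tau)$. If $z_j=(t_j,\omega_j,m_j)\in{\cal L}_{[0,\tau)}$ converges to $(\tau,\omega,m)$, then $\Phi(z_j)$ is constant for large $j$.
\end{lem}

\begin{proof}
Write $r=r(\tau)$. Fix $\rho>0$ such that every $g_t$ has injectivity radius greater than $3\rho$. Take a partition of $\R/\Z$ which cuts $\omega$ into arcs of $g_\tau$-length less than $\rho$. Let $P$ be the corresponding inscribed $g_\tau$-geodesic polygon. For large $j$, let $P_j$ be the $g_{t_j}$-geodesic polygon inscribed in $\omega_j$ at the same parameter values.

Birkhoff's homotopy, which replaces a growing initial part of each arc by a minimizing geodesic, joins $\omega_j$ to $P_j$ without increasing the length. These homotopies converge to the one joining $\omega$ to $P$. Transporting the caps, we obtain
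\[
\Phi(z_j)=\Phi(t_j,P_j,m_j'),\qquad m_j'\to m',
\]
and $P_j\to P$ in $C^1$ on each interval of the partition. We distinguish three cases.

\begin{enumerate}
\item[(a)] \emph{The loop $\omega$ is not a reparametrized closed geodesic of length $2r$.} Then we can choose the partition so that $L_\tau(P)<2r$. Consider the $g_t$-geodesic polygons with $\tau-\varepsilon<t<\tau$ whose vertices lie in the $\varepsilon$-balls about those of $P$, each with its cap near $m'$. For small $\varepsilon$, they form a connected subset of ${\cal L}_{[0,\tau)}$. This subset contains $(t_j,P_j,m_j')$ for large $j$, and $\Phi$ is constant on it.

\item[(b)] \emph{The loop $\omega$ is a reparametrized closed geodesic of length $2r$, and all of its arcs of length $r$ are stable.} Denote by $\langle\cdot\rangle$ the average over these arcs $\gamma$, with the initial point distributed by arc length. As in Green's argument \cite{G63},
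\[
\langle I_\gamma({\sf s})\rangle=\frac{\pi^2}{2r}-\frac14\int_PK.
\]
Averaging \eqref{eq:speed} therefore gives
\[
\frac12\int_Ph_\tau+\langle 2I_\gamma({\sf s})-\delta(\gamma)\rangle<-r'(\tau).
\]
The second term is nonnegative, so $-\int_Ph_\tau-2r'(\tau)>0$. By continuity, there is $t_*<\tau$ such that for all large $j$, the function
\[
t\mapsto L_t(P_j)-2r(t)
\]
is increasing on $[t_*,\tau]$. It is nonpositive at $t_j$. Thus $(t,P_j,m_j')\in{\cal L}_{[0,\tau)}$ for $t_*\le t\le t_j$, and $\Phi(z_j)=\Phi(t_*,P_j,m_j')$. For large $j$, this equals $\Phi(t_*,P,m')$ by (F1).

\item[(c)] \emph{The loop $\omega$ is a reparametrized closed geodesic of length $2r$, and it has an unstable arc $\alpha$ of length $r$.} Parametrize $P$ and $P_j$ with constant speed, from suitable initial points. This does not change the values of $\Phi$, and we obtain
\[
P=\alpha\bar\beta,\qquad P_j=\alpha_j\bar\beta_j,\qquad\alpha_j\to\alpha,\quad\beta_j\to\beta,\qquad
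L_{t_j}(\alpha_j)=L_{t_j}(\beta_j)\le r(t_j).
\]
As $\alpha$ is unstable, there is a smooth path $\gamma$ with the same endpoints which is pointwise within $\rho$ of $\alpha$ and has $L_\tau(\gamma)<r$. Choose smooth paths $\gamma_j$ with the endpoints of $\alpha_j$ such that $\gamma_j\to\gamma$ in $C^1$. Then $L_{t_j}(\gamma_j)\le r(t_j)$ for large $j$.

For $\xi\in[0,1]$, consider the loop which follows $\gamma_j|_{[0,\xi]}$, passes to $\alpha_j(\xi)$ along the minimizing $g_{t_j}$-geodesic, and returns along $\alpha_j|_{[0,\xi]}$. Since $\gamma_j(1)=\alpha_j(1)$, the triangle inequality bounds its length by $L_{t_j}(\gamma_j)+L_{t_j}(\alpha_j)\le2r(t_j)$. These loops join a constant loop to a reparametrization of $\gamma_j\bar\alpha_j$. Transporting the cap $0$ along them, we get a convergent sequence of caps $m_j''$ with $\Phi(t_j,\gamma_j\bar\alpha_j,m_j'')=0$. By (F3) for the paths $\alpha_j,\beta_j,\gamma_j$,
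\[
\Phi(z_j)=-\Phi(t_j,\beta_j\bar\gamma_j,-m_j'-m_j''),
\]
where both sides may be $\infty$. The loops $\beta_j\bar\gamma_j$ converge to $\beta\bar\gamma$, which is shorter than $2r$. By case (a), the right-hand side is constant for large $j$.\qedhere
\end{enumerate}
\end{proof}

We finally extend filling functions in time.

\begin{lem}\label{lem:extend}
\begin{enumerate}
\item[{\rm(i)}] If $0<\tau\le T$, every filling function over $[0,\tau)$ extends to one over $[0,\tau]$.
\item[{\rm(ii)}] If $0\le\tau<T$, every filling function over $[0,\tau]$ extends to one over $[0,\tau+\varepsilon]$ for some $\varepsilon>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), let $z\in{\cal L}_{\{\tau\}}$. Cut its loop into two paths of equal length and apply Lemma \ref{lem:approx} with $k=2$. By the continuity of ${\cal A}$, $z$ is the limit of a sequence $z_j\in{\cal L}_{[0,\tau)}$. Define $\Phi(z)$ as the eventual value of $\Phi(z_j)$. This value exists by Lemma \ref{lem:limit}, and it does not depend on the sequence, as we see by interlacing two sequences.

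Every point at time $\tau$ is arbitrarily close to earlier points with the same value. So Lemma \ref{lem:limit} also shows that the extension is locally constant. Property (F2) passes to the limit. By Lemma \ref{lem:approx} with $k=3$, every theta graph at time $\tau$ is a limit of theta graphs at earlier times; we choose two of the caps to converge and let the third be minus their sum. Hence (F3) passes to the limit as well.

For (ii), write ${\cal L}={\cal L}(g_\tau,r(\tau))$. We claim that for some $\theta>0$, the function $\Phi$ has the same value at any two points of ${\cal L}$ at distance less than $3\theta$. Otherwise there are pairs $(\omega_j,m_j)$, $(\omega_j',m_j')$ with different values whose distance tends to $0$. By (F2), we may assume that the caps are bounded. Parametrize the curve $(\omega_j,\omega_j')$ in $S\times S$ with constant speed. This changes neither the distance nor the values, and it makes both sequences uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, they have a common subsequential limit in ${\cal L}$. This contradicts (F1).

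We also claim that there is $\varepsilon>0$ with the following property for all $t\in[\tau,\tau+\varepsilon]$. Every point of ${\cal L}(g_t,r(t))$ is within $\theta$ of a point of ${\cal L}$, and every theta graph for $(g_t,r(t))$ is, face by face, within $\theta$ of a theta graph for $(g_\tau,r(\tau))$. Indeed, take theta graphs at times $t_j\to\tau$. Write their paths as $\gamma_{i,j}\circ\sigma_{i,j}$, where $\gamma_{i,j}$ has constant speed. Along a subsequence, $\gamma_{i,j}\to\gamma_i$ with $L_\tau(\gamma_i)\le r(\tau)$. For large $j$, the paths $\gamma_i\circ\sigma_{i,j}$ are as close as we like to the given ones. By the continuity of ${\cal A}$, they carry caps close to the given caps and with sum zero. So there is no sequence of counterexamples. Loops are treated in the same way.

For $t\in[\tau,\tau+\varepsilon]$, let $\Phi(t,\omega,m)$ be the value of $\Phi$ at any point of ${\cal L}$ within $\theta$ of $(\omega,m)$. By the first claim, this is well defined, is locally constant, and agrees with the given function at time $\tau$. It satisfies (F2), and it satisfies (F3) by the second claim.
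\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:transport}}]
Consider the filling functions over intervals containing $0$ which extend the given one, ordered by extension. The union of a chain is again such a function. By Zorn's lemma there is a maximal one, and by Lemma \ref{lem:extend} its interval is $[0,T]$.
\end{proof}

\subsection{The area bound and the equality case}

\begin{prop}\label{prop:intrinsic}
Let $g$ be a metric on $S$ of area $A$.
\begin{enumerate}
\item[{\rm(i)}] If $(g,r_0)$ has a filling function, then $A\ge4r_0^2/\pi$.
\item[{\rm(ii)}] If $A=4\ell^2/\pi$ and $(g,r_0)$ has a filling function for every $r_0\in(0,\ell)$, then $K\equiv\pi^2/\ell^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that (i) fails. Then we can choose $c>\pi^2$ with $r_0^2>cA/(4\pi)$. Let $g_t$ be the Ricci flow starting from $g$, and put
\begin{equation}\label{eq:r}
r(t)=\sqrt{r_0^2-2ct}.
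\end{equation}
This function has a positive lower bound on $[0,A/(8\pi))$. Since $h_t=K_{g_t}$, $\delta\ge0$ and $-r'=c/r>\pi^2/r$, condition \eqref{eq:speed} holds. By Proposition \ref{prop:transport}, $(g_t,r(t))$ has a filling function $\Phi$ for every $t<A/(8\pi)$.

Fix a smooth sweepout of $S$ by parallel circles. By Theorem \ref{thm:flow}, all of these circles have $g_t$-length at most $2r(t)$ when $t$ is close to $A/(8\pi)$. Suitably oriented, they form a path in ${\cal L}(g_t,r(t))$ from a constant loop with cap $0$ to a constant loop with cap $1$. By (F1) and (F2), $e=0$, which is a contradiction.

Suppose now that (ii) fails. Choose a nonzero smooth function $\zeta\ge0$ such that $K\ne\pi^2/\ell^2$ on its support. Let $\gamma$ be a stable geodesic of length $\ell$ with $I_\gamma({\sf s})=0$. Then ${\sf s}$ minimizes the index form, so it solves the Jacobi equation, and $K=\pi^2/\ell^2$ along $\gamma$. Hence $\delta$ is positive on the set of stable geodesics of length $\ell$ which meet the support of $\zeta$. This set is compact. After multiplying $\zeta$ by a small positive constant, we thus have
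\begin{equation}\label{eq:zeta}
\int_\gamma\zeta\le\delta(\gamma)\qquad\text{for every stable geodesic $\gamma$ of length $\ell$.}
\end{equation}

Put $h=K_g+\zeta$ and $g_t=\exp(-2th)\,g$. Fix $c>\pi^2$ and define $r(t)$ by \eqref{eq:r}. There is $\varepsilon>0$ such that \eqref{eq:speed} holds whenever $0\le t\le\varepsilon$ and $\ell-\varepsilon<r_0<\ell$. Otherwise a sequence of counterexamples would subconverge to a stable $g$-geodesic $\gamma$ of length $\ell$ with $\int_\gamma\zeta-\delta(\gamma)\ge(c-\pi^2)/\ell$, contrary to \eqref{eq:zeta}.

We apply Proposition \ref{prop:transport} and part (i), and let $r_0\to\ell$. This gives
\[
\area(S,g_t)\ge\frac4\pi(\ell^2-2ct),\qquad0\le t\le\varepsilon,
\]
with equality at $t=0$. Differentiating at $t=0$ and using the Gauss--Bonnet theorem, we get
\[
-8\pi-2\int_S\zeta\ge-\frac{8c}{\pi}.
\]
Letting $c\to\pi^2$ yields $\int_S\zeta\le0$, which is a contradiction.
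\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:area}}]
The first assertion of (i) follows from Lemma \ref{lem:construct} and Proposition \ref{prop:intrinsic} (i) as $r_0\to\ell$. For the second, apply the first to $f^*g_M+\varepsilon g'$, where $g_M$ is the metric of $M$ and $g'$ is any metric on $S$, and let $\varepsilon\to0$.

In (ii), the metric $g$ is round with diameter $\ell$ by Proposition \ref{prop:intrinsic} (ii). Fix $p\in S$. Let $\gamma_\theta:[0,\ell]\to S$, $\theta\in S^1$, be the unit speed meridians from $p$ to its antipode $p^*$. As in Lemma \ref{lem:construct}, they have lifts $v_\theta(s)$ for $s<\ell$. These are continuous in $(\theta,s)$ and satisfy $|v_\theta(s)|\le s$. Consider the open set
\[
O=\{\theta\mid |v_\theta(s)|<s\text{ for some }s<\ell\}.
\]
For $\theta\in O$, the lift stays in a compact part of $Z$ by \eqref{eq:gauss}. So it extends to $s=\ell$, continuously in $(\theta,s)$. The fiber of $Z$ over $(p,p^*)$ is discrete, and hence $v_\theta(\ell)$ is a constant vector $v_*$ on each component of $O$. There we have $|v_\theta(s)|\le|v_*|+\ell-s$ by \eqref{eq:gauss}. For $s<\ell$, this inequality passes to the closure of the component. Since $|v_*|<\ell$, the closure lies in $O$. Thus $O$ is empty or all of $S^1$.

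If $O=S^1$, the lifts define a continuous map $v:S\to T_{f(p)}M$, and $\exp_{f(p)}(\xi v)$, $0\le\xi\le1$, contracts $f$ in $U$. This is excluded by Assumption \ref{assum:f} (ii). Therefore $|v_\theta(s)|=s$ for all $\theta$ and all $s<\ell$. The curve $f\circ\gamma_\theta$ has speed at most $1$. By the Gauss lemma and the invertibility of ${\rm d}\exp_{f(p)}$ along $v_\theta$, the curve $v_\theta$ is radial. So $f\circ\gamma_\theta$ is a unit speed geodesic. As $p$ and $\theta$ are arbitrary, $f$ is a totally geodesic isometric immersion.
\end{proof}

\section{Open three-manifolds}\label{sect:open}

In this section, $M$ is an open three-manifold. For $a>0$ and a nonempty open set $U\subset M$, let
\[
\lambda_a(U)=\inf\left\{\int_U\left(a|\nabla\varphi|^2+\Scal\varphi^2\right)\ \Big|\ \varphi\in C_0^\infty(U),\ \int_U\varphi^2=1\right\}.
\]
Following \cite{L26}, we define the bottom of the spectrum at infinity and the conjugate radius at infinity by
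\[
\Lambda_{a,\infty}(M)=\sup_C\lambda_a(M\setminus C),\qquad\conj_\infty(M)=\sup_C\conj(M\setminus C),
\]
where $C$ runs over the compact subsets of $M$. Note that $\conj(M)\le\conj_\infty(M)$. For $a<8$, put $\kappa_a=(6-a)/(8-a)$.

\begin{thm}\label{thm:open}
Let $0<a<6$.
\begin{enumerate}
\item[{\rm(i)}] Let $o\in M$, $\ell>0$, $R_1\ge0$ and $R_2>R_1+\ell$. If the annulus $U=\{R_1<d(o,\cdot)<R_2\}$ satisfies $\conj(U)\ge\ell$, then
\[
\lambda_a(U)\le\frac{2\pi^2}{\ell^2}+\frac{2\pi^2}{\kappa_a(R_2-R_1-\ell)^2}.
\]
\item[{\rm(ii)}] If $\Lambda_{a,\infty}(M)\ge\sigma>0$, then
\[
\conj_\infty(M)\le\pi\sqrt{2/\sigma}.
\]
\end{enumerate}
\end{thm}

Part (ii) answers Liu's question. Part (i) with $R_1=0$ replaces the constant \eqref{eq:Ca} by $1$ in \cite[Theorem 1.4]{L26}.

As in \cite{GL26, L26}, we find spheres as Gromov's $\mu$-bubbles, for which we use the following existence theorem (\cite[Section 3]{CL24}). Let $W$ be a compact connected oriented Riemannian three-manifold whose boundary is divided into two nonempty unions of components $\partial_-W$ and $\partial_+W$. Let $u>0$ be smooth on $W$ and let $\beta>0$. Let $h$ be smooth in the interior of $W$, with $h\to+\infty$ at $\partial_-W$ and $h\to-\infty$ at $\partial_+W$. Fix a collar $\Omega_0$ of $\partial_-W$. Then
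\begin{equation}\label{eq:bubble}
\Omega\mapsto\int_{\partial\Omega\setminus\partial W}u^\beta-\int_W({\bf 1}_\Omega-{\bf 1}_{\Omega_0})hu^\beta
\end{equation}
has a smooth minimizer among the regions which agree with $\Omega_0$ near $\partial W$. The closed surface $\partial\Omega\setminus\partial W$ is homologous to $\partial_-W$.

Let $\Sigma$ be a component of this surface, with outer unit normal $\nu$, second fundamental form $B$ and mean curvature $H={\rm div}_\Sigma\,\nu$. With $v=\log u$, the first and second variations of \eqref{eq:bubble} give
\begin{equation}\label{eq:stable}
\begin{gathered}
H=h-\beta\partial_\nu v,\\
\int_\Sigma u^\beta\Bigl\{|\nabla^\Sigma\phi|^2-\bigl(\Ric(\nu,\nu)+|B|^2-\beta\nabla^2v(\nu,\nu)+\partial_\nu h\bigr)\phi^2\Bigr\}\ge0
\end{gathered}
\end{equation}
for all $\phi\in C^\infty(\Sigma)$. The next computation is standard; we include it to keep track of the constants.

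\begin{lem}\label{lem:bubble}
Let $0<a<8$ and $\beta=a/2$. Suppose that $u>0$ satisfies $-a\Delta u+\Scal u\ge\lambda u$. If a closed two-sided immersed surface $\Sigma$ satisfies \eqref{eq:stable}, then
\[
\lambda\area(\Sigma)\le4\pi\chi(\Sigma)+2\int_\Sigma\left(|\nabla h|-\kappa_ah^2\right).
\]
If $h=0$, then $\lambda\area(\Sigma)\le4\pi\chi(\Sigma)$ holds also for $a=8$.
\end{lem}

\begin{proof}
Write $Y=\partial_\nu v$. By the Gauss equation and $|B|^2\ge H^2/2$,
\[
\Ric(\nu,\nu)+|B|^2\ge\tfrac12\Scal+\tfrac34H^2-K_\Sigma.
\]
We also have $\beta\Delta u/u\le(\Scal-\lambda)/2$ and
\[
\nabla^2v(\nu,\nu)=\frac{\Delta u}{u}-|\nabla^\Sigma v|^2-Y^2-\Delta_\Sigma v-HY.
\]
Taking $\phi=u^{-\beta/2}$ in \eqref{eq:stable}, we get
\[
\frac\lambda2\area(\Sigma)\le2\pi\chi(\Sigma)+\int_\Sigma\left\{|\nabla h|-\beta\left(1-\frac\beta4\right)|\nabla^\Sigma v|^2-Q\right\},
\]
where
\[
Q=\frac34H^2+\beta HY+\beta Y^2=\frac34h^2-\frac\beta2hY+\beta\left(1-\frac\beta4\right)Y^2.
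\]
If $\beta<4$, minimizing over $Y$ gives $Q\ge\frac{3-\beta}{4-\beta}h^2=\kappa_ah^2$. If $\beta=4$ and $h=0$, then $Q=0$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:open}}]
We begin with (i), and write $\lambda=\lambda_a(U)$. Smooth and slightly rescale the function $d(o,\cdot)-(R_1+R_2)/2$. For numbers $w<R_2-R_1-\ell$ arbitrarily close to $R_2-R_1-\ell$, we obtain a smooth function $\rho$ on $M$ with $|\nabla\rho|\le1$ and regular values $\pm w/2$, such that
\[
\rho<-w/2\ \text{ on }\{d(o,\cdot)\le R_1+\ell/2\},\qquad\rho>w/2\ \text{ on }\{d(o,\cdot)\ge R_2-\ell/2\}.
\]
Take a smooth neighborhood of the compact set $\{|\rho|\le w/2\}$ with compact closure in $U$. The first Dirichlet eigenfunctions of its components give a function $u>0$ on it with $-a\Delta u+\Scal u\ge\lambda u$. Fix also a geodesic ray from $o$. If $M$ is not orientable, we pass to the orientable double cover, pull back $U$, $\rho$ and $u$, and choose one lift of the ray.

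The ray meets $U$ in a properly embedded arc, whose intersection number with $\{\rho=-w/2\}$ is odd. For a component $W$ of $\{|\rho|\le w/2\}$, put $\partial_\pm W=W\cap\{\rho=\pm w/2\}$. We can choose $W$ so that $\partial_-W$ has odd intersection number with the ray. The same is then true of the homologous surface $\partial_+W$, so both are nonempty. The function
\[
h=-\frac{\pi}{\kappa_aw}\tan\frac{\pi\rho}{w}
\qquad\text{satisfies}\qquad
|\nabla h|-\kappa_ah^2\le\frac{\pi^2}{\kappa_aw^2}.
\]
Let $\Omega$ minimize \eqref{eq:bubble} with $\beta=a/2$. Some component $\Sigma$ of $\partial\Omega\setminus\partial W$ has odd intersection number with the ray, and so it is not null-homotopic in $U$. By Lemma \ref{lem:bubble},
\begin{equation}\label{eq:bubble-area}
\left(\lambda-\frac{2\pi^2}{\kappa_aw^2}\right)\area(\Sigma)\le4\pi\chi(\Sigma).
\end{equation}

Suppose that the factor on the left is positive. Then the orientable surface $\Sigma$ is a sphere. A geodesic of length less than $\ell$ with endpoints on $\Sigma$ stays within $\ell/2$ of $\Sigma$. It therefore lies in $U$ and has nonconjugate endpoints. Thus the inclusion of $\Sigma$ satisfies Assumption \ref{assum:f}, and $\area(\Sigma)\ge4\ell^2/\pi$ by Theorem \ref{thm:area}. Now \eqref{eq:bubble-area} gives
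\[
\lambda-\frac{2\pi^2}{\kappa_aw^2}\le\frac{2\pi^2}{\ell^2}.
\]
This is trivially true if the factor is not positive. Letting $w\to R_2-R_1-\ell$ proves (i).

For (ii), let $0<\ell<\conj_\infty(M)$. For all large $R_1$ and all $R_2>R_1+\ell$, the annulus $U$ in (i) satisfies $\conj(U)\ge\ell$. We let $R_2\to\infty$ and then $R_1\to\infty$. By the monotonicity of $\lambda_a$ in the domain, $\sigma\le\Lambda_{a,\infty}(M)\le2\pi^2/\ell^2$. This proves (ii).
\end{proof}

\begin{rem}
Both the constant and the range of $a$ in Theorem \ref{thm:open} (ii) are optimal. The product of $\R$ with the round sphere of radius $\sqrt{2/\sigma}$ gives equality for every $a$. On the other hand, Liu \cite[Proposition 7.3]{L26} gives a complete metric on $\R\times T^2$ without conjugate points and with $\Lambda_{6,\infty}=2$, so no finite bound holds for $a\ge6$. Our argument does not address Gromov's conjecture for open manifolds of dimension greater than three.
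\end{rem}

\section{Closed manifolds}\label{sect:closed}

By Theorem \ref{thm:area} with $U=M$, every upper bound for the least area of a homotopically nontrivial two-sphere is also an upper bound for the conjugate radius. We give three cases in which the result is sharp.

\begin{cor}
Let $M$ be a closed connected Riemannian manifold.
\begin{enumerate}
\item[{\rm(i)}] Suppose that $\dim M=3$ and $\lambda_1(-a\Delta+\Scal)\ge\sigma>0$. If $\pi_1(M)$ is infinite and $0<a<6$, or if $\pi_2(M)\ne0$ and $0<a\le8$, then $\conj(M)\le\pi\sqrt{2/\sigma}$.
\item[{\rm(ii)}] Suppose that $M$ is oriented, has dimension $3\le n\le7$, and admits a map of nonzero degree to $S^2\times T^{n-2}$. If $\Scal\ge2$, then $\conj(M)\le\pi$.
\item[{\rm(iii)}] Suppose that $M=\mathbb{CP}^n$ carries the metric $\omega(\cdot,J\cdot)$, where $\omega$ is a positive multiple of the Fubini--Study form and $J$ is any almost complex structure compatible with $\omega$. Then
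\[
{\rm vol}(M)\ge\frac1{n!}\left(\frac{4\conj(M)^2}{\pi}\right)^n.
\]
\end{enumerate}
\end{cor}

\begin{proof}
For (i), let $u>0$ be a first eigenfunction. If $\pi_1(M)$ is infinite, the universal cover $\tilde M$ is open. The lift of $u$ is a positive supersolution, which shows that $\lambda_a(\tilde M)\ge\sigma$. So Theorem \ref{thm:open} (ii) applies.

If $\pi_2(M)\ne0$, put $\beta=a/2$. By Meeks--Yau \cite{MY80}, the least area of a homotopically nontrivial sphere in the metric $u^\beta g_M$ is attained by a smooth immersion. This sphere is two-sided, and it satisfies \eqref{eq:stable} with $h=0$. By Lemma \ref{lem:bubble}, its area in $g_M$ is at most $8\pi/\sigma$. Now apply Theorem \ref{thm:area}.

Under the hypotheses of (ii), Zhu \cite{Z20} proved that $M$ contains homotopically nontrivial two-spheres, and that the infimum of their areas is at most $4\pi$. Theorem \ref{thm:area} gives the assertion.

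In (iii), let $A$ be the integral of $\omega$ over a projective line, so that ${\rm vol}(M)=A^n/n!$. By Gromov \cite{G85}, the class of a line contains a $J$-holomorphic sphere. Its area is $A$, and hence $A\ge4\conj(M)^2/\pi$ by Theorem \ref{thm:area}.
\end{proof}

\begin{rem}
Equality holds in (i) and (ii) for the products of a round two-sphere with a circle and with a flat torus, and in (iii) for the Fubini--Study metric. For $0<a\le16/3$ and infinite fundamental group, (i) is due to Liu \cite[Corollary 1.6]{L26}, who also determined the equality case in that range.
\end{rem}

\end{document}
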